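\documentclass{elsarticle}
\usepackage{amsfonts,amsmath,amssymb,mathrsfs,geometry}
\def\qed{\strut\hfill $\Box$}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\def\para#1{\vskip .4\baselineskip\noindent{\bf #1}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\K{\mathcal{K}}
\def\J{\mathcal{J}}
\def\F{\mathscr{F}}
\def\e{\varepsilon}
\def\d{\mathrm{d}}
\numberwithin{equation}{section}
\begin{document}
\begin{frontmatter}
\title{Arrhenius law and exponential exit times for stochastic differential equations driven by fractional Brownian motion and Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the exit from a bounded domain for a nonlinear dynamical system perturbed by small nondegenerate fractional noise. All Hurst parameters are allowed for additive noise, and those above $1/4$ for multiplicative noise. Two results of the Markovian theory are extended to this setting. Firstly, we prove the Arrhenius law and, for domains attracted to the equilibrium, locate the exit point. The exponent is a quasi-potential built from the Riemann--Liouville kernel, and it can be strictly larger than the one obtained by minimizing the usual action functional over all time horizons. Secondly, we prove that the exit time divided by its mean converges in law to a standard exponential variable, in spite of the memory of the noise. Both laws hold for characteristic boundaries and for transitions in a double well. The proofs combine pathwise estimates, It\^o calculus for the underlying Brownian motion, and an auxiliary process that is reset in each time block.
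\end{abstract}
\end{frontmatter}

\section{Introduction}\label{se-1}
A stable system exposed to weak noise eventually leaves the neighbourhood of its equilibrium. Since the work of Kramers \cite{Kramers}, such escapes have served as the basic model of chemical reactions and of other rare transitions. The classical description has two parts: the mean escape time is exponentially large in the inverse noise intensity, and the escape time is approximately exponentially distributed. The second property expresses a loss of memory. It is therefore natural to ask whether either property survives when the noise itself has long memory.

The standard model of such a noise is fractional Brownian motion (fBm) \cite{MVN}, the centered Gaussian process with $B_0=0$ and $\E|B_t-B_s|^2=|t-s|^{2H}$, where $H\in(0,1)$. For $H=\frac12$ it is Brownian motion (Bm), and otherwise it is not a Markov process. Let $B=(B^1,\dots,B^m)$ have independent fBm components with Hurst parameters $H_1,\dots,H_m$. Some of these may equal $\frac12$, so mixed noise is included. We consider
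\begin{equation}\label{sde}
\d X^\e_t=b(X^\e_t)\,\d t+\e\,\sigma(X^\e_t)\,\d B_t,\qquad X^\e_0=x\in\R^d,
\end{equation}
and the exit time $\tau^\e=\inf\{t\ge0:X^\e_t\notin D\}$ from a bounded open set $D$ which contains a stable equilibrium $0$ of $b$. Precise conditions are listed in Sections \ref{se-2} and \ref{se-3}.

For Bm, Freidlin and Wentzell \cite{FW} proved that $\e^2\log\E\tau^\e$ converges to the minimum of the quasi-potential on $\partial D$, and they located the exit point. Day \cite{Day} proved the exponential law. Galves, Olivieri and Vares \cite{GOV} obtained it for transitions in a double well, and Martinelli, Olivieri and Scoppola \cite{MOS} derived it from the synchronization of solutions. Gaussian perturbations that are ordinary functions of time are discussed in \cite[Chapter 4]{FW}.

For fBm, Millet and Sanz-Sol\'e \cite{MSS} established large deviations on a fixed time interval; see also Friz and Victoir \cite{FV}. Eichinger, Kuehn and Neam\c{t}u \cite{EKN} estimated the probability of leaving a neighbourhood of a stable slow manifold. Ergodicity at fixed noise intensity was studied by Hairer \cite{Hairer}, Deya, Panloup and Tindel \cite{DPT} and Li and Sieber \cite{LS}, and synchronization by Blessing and Ghani Varzaneh \cite{BG}. For a scalar linear equation the exit problem is a level crossing problem for a Gaussian process, to which the extreme value theory of Berman \cite{Berman} and Pickands \cite{Pickands} applies. In the physics literature, Sliusarenko et al.\ \cite{SGCSM} observed exponentially distributed escape times in simulations, and Meerson and Sasorov \cite{MS} computed tails of stationary laws by the optimal fluctuation method. We know of no proof of either the Arrhenius law or the exponential law for a nonlinear equation (\ref{sde}) with $H\ne\frac12$.

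The classical proofs restart the process whenever it comes close to $0$. This is not possible here, because a solution near $0$ may be in the middle of a large fluctuation of the noise. The difficulty affects the answer as well as the proof: for $H<\frac12$, minimizing the finite-time action over all horizons can give the wrong exponent (see Remark \ref{naive}).

Our first main result identifies the correct exponent (see Theorem \ref{thm1}). For $g\in L^2(\R_+;\R^m)$, let $\psi^g$ solve
\[
\d\psi_t=b(\psi_t)\,\d t+\sigma(\psi_t)\,\d h_t,\qquad \psi_0=0,\qquad h^i_t=a_i\int_0^t(t-s)^{H_i-\frac12}g^i_s\,\d s,
\]
where $a_i$ is the normalizing constant of the Mandelbrot--Van Ness representation. Put
\begin{equation}\label{V}
V(z)=\inf\Big\{\frac12\int_0^T|g_s|^2\,\d s:\ T>0,\ \psi^g_T=z\Big\},\qquad \bar V=\min_{\partial D}V.
\end{equation}
We show that $\e^2\log\E\tau^\e\to\bar V$. Our second main result is that $\tau^\e/\E\tau^\e$ converges in law to a standard exponential variable (see Theorem \ref{thm2}). We do not determine the prefactor of $\E\tau^\e$.

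The method shares some features with the work of Pei, Inahama and Xu \cite{PIX} on averaging for mixed equations. They treat the fBm pathwise after localizing its norm, reserve It\^o calculus for the Bm, and compare the solution with an auxiliary process of Khasminskii type \cite{Khas} that is reset at the breakpoints of a time grid. We use a similar scheme on exponentially long time intervals, with the Bm that generates $B$. Each reset is made during a stretch on which the noise is small, and it is then realized by a very small adapted shift of the Bm. This reduces the exit problem to rare events of the noise in disjoint windows. We prove that any such events obey a Poisson law, using an inequality of Chen, Dafnis and Paouris \cite{CDP}. We also borrow the use of synchronization from \cite{MOS}, the merging of solutions by a Girsanov shift from \cite{Hairer,DPT}, and a concentration-compactness argument in the spirit of Lions \cite{Lions}.

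Section \ref{se-2} collects notation and facts about the noise and the pathwise flow. The Arrhenius law and the exit location are treated in Section \ref{se-3}, and the exponential law in Section \ref{se-4}. Appendix A proves the decorrelation estimates. The remaining technical lemmas are proved in Appendix B.

\section{Preliminaries}\label{se-2}
Let $W$ be a two-sided Bm in $\R^m$, and let $\F_t$ be the completed $\sigma$-field generated by its increments before time $t$. Following \cite{MVN}, we take
\[
B^i_t=\int_\R k_i(t,s)\,\d W^i_s,\qquad k_i(t,s)=a_i\big((t-s)_+^{H_i-\frac12}-(-s)_+^{H_i-\frac12}\big).
\]
A {\it control} is a function $g\in L^2(\R;\R^m)$, and $\|g\|$ is its $L^2$ norm. We put $(\K g)^i_t=\int k_i(t,s)g^i_s\,\d s$. Translating $g$ in time translates the increments of $\K g$. Moreover $\K$ is causal: the increments of $\K g$ before time $t$ depend only on $g\mathbf 1_{(-\infty,t]}$.

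The following conditions are in force in the whole paper.
\begin{enumerate}
\item[(A1)] The maps $b:\R^d\to\R^d$ and $\sigma:\R^d\to\R^{d\times m}$ are smooth and bounded together with all their derivatives, and $\sigma\sigma^\top$ is uniformly positive definite.
\item[(A2)] Either $\sigma$ is constant, or $\min_iH_i>\frac14$ and $\max_iH_i-\min_iH_i<\frac12$.
\end{enumerate}
Condition (A2) covers a single Hurst parameter $H>\frac14$, as well as the mixture of a Bm with an fBm with $H>\frac12$. The drift may be cut off away from $\bar D$ without changing $\tau^\e$ or $\bar V$, so its boundedness is no restriction.

If $\sigma$ is constant, a {\it driver} on a compact interval $I$ is a continuous path $\omega$ modulo constants, $\|\omega\|_I$ is its oscillation, and we set $\alpha=\frac12$. Otherwise we fix $\alpha\in(\frac14,\frac12)\setminus\{\frac13\}$ with $\max_iH_i-\frac12<\alpha<\min_iH_i$. A driver is then a geometric $\alpha$-H\"older rough path, and $\|\omega\|_I$ is its homogeneous norm. The paths $\e B$ and $\K g$ are identified with their canonical lifts. In particular, Brownian components are integrated in the Stratonovich sense.

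Let $\phi_{s,t}(y,\omega)$ be the flow of $\d Y=b(Y)\,\d t+\sigma(Y)\,\d\omega$, and let $\phi^0_t$ be the flow of $b$. A solution of this equation is called a {\it trajectory driven by $\omega$}. Thus $X^\e_t=\phi_{0,t}(x,\e B)$. We use the following standard facts. For rough paths they are found in \cite[Chapters 9--11 and 15]{FV}. For constant $\sigma$ they follow from ordinary differential equations and the theorems of Fernique and Schilder.
\begin{enumerate}
\item[(P1)] The maps $\phi_{s,t}(\cdot,\omega)$ are diffeomorphisms. The paths $\phi_{s,\cdot}(y,\omega)$ and $\nabla\phi_{s,\cdot}(y,\omega)$ depend continuously on $(y,\omega)$ in the uniform norm. If $|I|+\|\omega\|_I\le R$, then $\nabla\phi$, $(\nabla\phi)^{-1}$, $\nabla^2\phi$ and the $\alpha$-H\"older norms in $t$ of $\nabla\phi_{s,t}(y)$ and $\sigma(\phi_{s,t}(y))$ are bounded by a constant $C_R$.
\item[(P2)] For $h\in C^1$, the translated driver $\omega+h$ is jointly continuous in $(\omega,h)$, and translation adds $\sigma(Y)\dot h$ to the drift. The lift of $B$ is defined, as a limit of piecewise linear approximations, on a set of paths of full measure that is invariant under addition of $C^1$ paths. It commutes with this addition.
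\item[(P3)] We have $\P(\|\e B\|_I>r)\le C_Ie^{-c_Ir^2/\e^2}$. The drivers $\e B$ on $I$ satisfy a large deviation principle at speed $\e^{-2}$ with the good rate function $\omega\mapsto\inf\{\frac12\|g\|^2:\K g=\omega\text{ on }I\}$.
\end{enumerate}
The level sets in (P3) are compact. Hence weak convergence $g_n\rightharpoonup g$ implies that $\K g_n\to\K g$ as drivers on every compact interval. Translates of a fixed control tend weakly to zero, so for each $T$
\begin{equation}\label{decay}
\sup_{t}\|\K g\|_{[t,t+1]}\le C_*\|g\|,\qquad \lim_{|t|\to\infty}\|\K g\|_{[t,t+T]}=0.
\end{equation}

The next two lemmas are proved in Appendix B.
\begin{lem}\label{inverse}
There is a linear map $\J$ from compactly supported $\alpha$-H\"older functions $v:\R\to\R^m$ to continuous controls such that $(\K\J v)'=v$ and $\J v(t)$ depends only on the values of $v$ before time $t$. If $v$ is supported in an interval of length one, then $\|\J v\|\le C\|v\|_{C^\alpha}$. The set $\J(C_c^\infty)$ is dense in $L^2$.
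\end{lem}

\begin{lem}\label{girsanov}
Let $g$ be a progressively measurable random control that vanishes at negative times. For every $a>0$, the total variation distance between the laws of $B+\K g$ and $B$ is at most $a+\P(\|g\|>a)$.
\end{lem}

Put $\theta=1-\max_iH_i\in(0,1)$. Given $t_0\in\R$ and $\Delta>0$, let $\mathscr G_k$ be the completed $\sigma$-field generated by the increments of $B$ in the window $[t_0+k\Delta,t_0+(k+1)\Delta]$. The following lemma is proved in Appendix A. It requires no regularity of the events and is uniform in the length of the windows.
\begin{lem}\label{decouple}
Let $F_k\in\mathscr G_k$. There is a constant $c>0$, depending only on the Hurst parameters, such that the following hold.
\begin{enumerate}
\item[(i)] If $\P(F_k)\le\frac12$ for all $k$, then $\P(F_0\cap\dots\cap F_{n-1})\le e^{-cn^\theta}$.
\item[(ii)] If $\P(F_k)\le e^{-16}$ for all $k$, then $\P(\sum_{k<n}\mathbf 1_{F_k}\ge n/8)\le e^{-cn^\theta}$.
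\item[(iii)] Let $\Delta$, $n$ and the events depend on $\e$. If $\P(F_k)=q$ for all $k$, and if $q\to0$ and $nq\to t\in(0,\infty)$ as $\e\to0$, then $\sum_{k<n}\mathbf 1_{F_k}$ converges in law to a Poisson variable with mean $t$.
\end{enumerate}
\end{lem}

Below, $c$ and $C$ are positive constants that do not depend on $\e$ and may change at each occurrence. Subscripts indicate further dependence.

\section{Arrhenius law and exit location}\label{se-3}
Let $D$ be bounded and open. Define the basin of $0$ and the set of escaping points by
\[
\mathcal A=\{y:\ \phi^0_t(y)\to0\text{ as }t\to\infty\},\qquad \mathcal E=\{y:\ \phi^0_t(y)\notin\bar D\text{ for some }t\ge0\}.
\]
We add two conditions.
\begin{enumerate}
\item[(A3)] $0\in D$, $b(0)=0$, and all eigenvalues of $\nabla b(0)$ have negative real part.
\item[(A4)] $\bar D\subset\mathcal A\cup\bar{\mathcal E}$, and every point of $\partial D$ is a limit of points outside $\bar D$.
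\end{enumerate}
We always assume that the orbit $\phi^0_t(x)$ of the initial point stays in $D$ and converges to $0$.

\begin{rem}{\rm
Condition (A4) excludes further traps in $D$. It holds for a smooth domain with $\bar D\subset\mathcal A$. It holds when $D$ is the basin itself, provided that this is bounded and equal to the interior of its closure. It also holds for a double well in which the stable manifold of the saddle is the common boundary of the two basins, with $D$ a large ball from which a small closed ball around the second well has been removed.}
\end{rem}

\begin{thm}\label{thm1}
Assume {\rm(A1)--(A4)}. Then $V$ is finite and continuous, $\bar V>0$, and the following hold as $\e\to0$.
\begin{enumerate}
\item[(i)] $\e^2\log\tau^\e\to\bar V$ in probability, and $\e^2\log\E\tau^\e\to\bar V$.
\item[(ii)] If in addition $\bar D\subset\mathcal A$, then $\P(X^\e_{\tau^\e}\in Z)\to0$ for every closed set $Z\subset\partial D$ with $\min_ZV>\bar V$.
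\end{enumerate}
\end{thm}

\begin{rem}\label{naive}{\rm
The controls in (\ref{V}) vanish at negative times, whereas those in (P3) need not. A direct transcription of the Freidlin--Wentzell formula would therefore give
\[
\bar V^\flat=\inf\{\tfrac12\|g\|^2:\ g\in L^2(\R),\ T>0,\ \phi_{0,T}(0,\K g)\in\partial D\}.
\]
This can be strictly smaller than $\bar V$. Take $d=m=1$, $\sigma=1$, $D=(-1,1)$ and $b(y)=-y$ near $\bar D$. Write the stationary fractional Ornstein--Uhlenbeck process as $O_t=\int_{-\infty}^t\lambda(t-s)\,\d W_s$. Then $\psi^g_T=\int_0^T\lambda(T-s)g_s\,\d s$, and the Cauchy--Schwarz inequality gives
\[
\bar V=\frac1{2\,\E O_0^2},\qquad \bar V^\flat=\inf_{T>0}\frac{1}{2\,\E(O_T-e^{-T}O_0)^2}.
\]
For $H<\frac12$ one has $\E[O_TO_0]<0$ for large $T$ \cite{CKM}. Hence $\bar V^\flat<\bar V$.}
\end{rem}

\subsection{A Priori Estimates}
By (A3), after a linear change of coordinates there are $\kappa,\rho>0$ such that $\{|y|\le2\rho\}\subset D$ and $\langle\nabla b(y)\zeta,\zeta\rangle\le-2\kappa|\zeta|^2$ for $|y|\le2\rho$. Put $U=\{|y|\le\rho\}$ and let $U^\circ$ be its interior. By (P1), there is $\eta>0$ such that $\|\omega\|_{[j,j+1]}\le\eta$ implies
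\begin{equation}\label{quiet}
\phi_{j,t}(U)\subset D\ \text{ for }t\in[j,j+1],\qquad \phi_{j,j+1}(U)\subset U^\circ,\qquad \sup_U|\nabla\phi_{j,j+1}|\le e^{-\kappa}.
\end{equation}

\begin{defn}{\rm
Let $i<j$ be integers. The interval $[i,j]$ is {\it quiet} for a driver $\omega$ if $\|\omega\|_{[n,n+1]}\le\eta$ for all integers $i\le n<j$. A trajectory $Y$ is {\it calm} on $[i,j]$ if $Y_n\in U$ for all integers $i\le n\le j$.}
\end{defn}

The next lemma, proved in Appendix B, moves one trajectory onto another. Fix a smooth $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,\frac14]$ and $\chi=1$ on $[\frac34,\infty)$. Put $\sigma^+=\sigma^\top(\sigma\sigma^\top)^{-1}$.
\begin{lem}\label{steer}
Let $s\le r$ and $y,y'\in\R^d$, and let $\omega$ be a driver. For $t\ge s$ define
\[
y_t=y+\chi(t-r)(y'-y),\qquad v_t=\sigma^+\big(\phi_{s,t}(y_t,\omega)\big)\nabla\phi_{s,t}(y_t,\omega)\,\dot y_t,
\]
so that $v$ is supported in $[r,r+1]$. Then $t\mapsto\phi_{s,t}(y_t,\omega)$ is the trajectory driven by $\omega+\K\J v$ that starts from $y$ at time $s$. If $r-s$, $|y-y'|$ and $\|\omega\|_{[s,r+1]}$ are at most $R$, then $\|\J v\|\le C_R|y-y'|$.
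\end{lem}
We often take $r=s$ and $y'=\phi_{s,s+1}^{-1}(z)$, and call this {\it steering to $z$} during $[s,s+1]$. It brings the trajectory to $z$ at time $s+1$ and leaves the increments of the driver outside $[s,s+1]$ unchanged. By (P1), the added control has norm at most $C_R|z-\phi_{s,s+1}(y)|$ when this distance and the norm of the driver are at most $R$.

\begin{lem}\label{entire}
The function $V$ is finite and continuous, and $\bar V>0$. If $Y$ is a trajectory on $\R$ driven by $\K g$, with $Y_n\in U$ for all integers $n\le0$, then $V(Y_t)\le\frac12\|g\|^2$ for every $t$.
\end{lem}
\para{Proof:} Steering the zero trajectory shows that $V$ is locally bounded. Suppose that $\psi^g_T=z$. After delaying $g$ we may assume $T\ge1$. Steering to $z'$ during $[T-1,T]$ gives $\sqrt{2V(z')}\le\|g\|+C_{\|g\|}|z-z'|$ for $|z-z'|\le1$. Hence $V$ is continuous. If $C_*\|g\|\le\eta$, then $\psi^g$ stays in $D$ by (\ref{decay}) and (\ref{quiet}). Hence $\bar V>0$.

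For the last assertion and an integer $s$, put $g_s=g\mathbf 1_{[s,\infty)}$. Let $Y^s$ be driven by $\K g_s$ with $Y^s_s=0$, so that $V(Y^s_t)\le\frac12\|g\|^2$ for $t>s$. Fix an integer $r_0\le\min(0,t)$ with $C_*\|g\mathbf 1_{(-\infty,r_0]}\|\le\eta$. By causality, all unit intervals before $r_0$ are quiet for every $\K g_s$. For integers $s<r<r_0$, (\ref{quiet}) gives
\[
|Y^s_{r_0}-\phi_{r,r_0}(Y_r,\K g_s)|\le2\rho e^{-\kappa(r_0-r)}.
\]
Letting first $s\to-\infty$ and then $r\to-\infty$, we get $Y^s_{r_0}\to Y_{r_0}$ as $s\to-\infty$. Thus $Y^s_t\to Y_t$, and the claim follows from the continuity of $V$. \qed

\begin{lem}\label{dichotomy}
Let $Y$ be driven by $\K g$ and stay in $\bar D$ at all large times. Suppose that $Y_n\notin U^\circ$ for infinitely many positive integers $n$. Then $\bar D\not\subset\mathcal A$. Moreover, $Y$ can be made to leave $\bar D$ by adding to $g$ a control of arbitrarily small norm that vanishes before an arbitrarily large time.
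\end{lem}
\para{Proof:} Let $Y_j\to y\in\bar D$ along a sequence of integers $j\to\infty$. Suppose that $y\in\mathcal A$. Then $\phi^0_T(y)\in U^\circ$ for some integer $T$, and (\ref{decay}) gives $Y_{j+T}\in U^\circ$ for large $j$ in the sequence. All late intervals are quiet, so $Y_n\in U^\circ$ for all large $n$, contrary to the assumption.

Hence $y\notin\mathcal A$, and $y\in\bar{\mathcal E}$ by (A4). Choose $z\in\mathcal E$ with $|z-y|<\delta<1$, and $T$ with $\phi^0_T(z)\notin\bar D$. For large $j$ in the sequence, $|Y_j-z|<2\delta$ and $\phi_{j,j+T}(z,\K g)\notin\bar D$. Steering to $z$ during $[j-1,j]$ requires a control of norm at most $C_{\|g\|}\delta$. \qed

\medskip
We now describe what the noise must do before an exit. Let $Z\subset\partial D$ be closed and nonempty, and let $1\le\ell<L$ be integers. Let $\mathfrak S_Z(\ell,L)$ be the set of drivers on $[0,L]$ that admit a trajectory $Y$ which is calm on $[0,\ell]$ and has one of the following properties:
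\begin{enumerate}
\item[(a)] for some $t\in[\ell,L]$, $Y$ stays in $\bar D$ on $[\ell,t]$ and $Y_t\in Z$;
\item[(b)] $Y$ stays in $\bar D$ on $[\ell,L]$, and for each $j\in\{1,\dots,L-\ell\}$ there is an integer $n\in[j,j+\ell]$ with $Y_n\notin U^\circ$.
\end{enumerate}
Since $Y_0$ ranges over the compact set $U$, the set $\mathfrak S_Z(\ell,L)$ is closed.

\begin{lem}\label{alarm}
Suppose that $Z=\partial D$ or that $\bar D\subset\mathcal A$, and put $V_Z=\min_ZV$. For every $\delta>0$ there are $\ell<L$ such that, for small $\e$,
\[
\P\big(\e B\in\mathfrak S_Z(\ell,L)\big)\le e^{-(V_Z-\delta)/\e^2}.
\]
\end{lem}
\para{Proof:} Let $m(\ell)$ be the infimum of $\frac12\|g\|^2$ over the controls for which some trajectory driven by $\K g$ is calm on $[0,\ell]$ and then reaches $Z$ without leaving $\bar D$ after time $\ell$. This sequence is nondecreasing. We first show that its limit $m_\infty$ satisfies
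\begin{equation}\label{minf}
m_\infty\ge V_Z.
\end{equation}

We may assume $m_\infty<\infty$. Choose controls $g_n$ with $\frac12\|g_n\|^2\to m_\infty$, and trajectories $Y^n$ driven by $\K g_n$ that are calm on $[-n,0]$, stay in $\bar D$ on $[0,t_n]$ and satisfy $Y^n_{t_n}\in Z$. If $[0,1]$ is quiet for $\K g_n$, then (\ref{quiet}) gives $t_n>1$ and $Y^n_1\in U$, and we move the origin of time forward by one unit. After finitely many moves we have $\|\K g_n\|_{[0,1]}>\eta$.

Along a subsequence, $g_n\rightharpoonup g$ and $Y^n\to Y$ locally uniformly on $\R$. Here $Y$ is driven by $\K g$, and $Y_j\in U$ for all integers $j\le0$. Also $\frac12\|g\|^2\le m_\infty$, and $g\ne0$ because $\|\K g\|_{[0,1]}\ge\eta$. If $t_n$ has a bounded subsequence, then $Y$ reaches $Z$, and Lemma \ref{entire} gives (\ref{minf}). Otherwise $Y$ stays in $\bar D$ on $[0,\infty)$, and there are two cases.

Suppose first that $Y_j\notin U^\circ$ for infinitely many $j>0$. By Lemma \ref{dichotomy}, $\bar D\not\subset\mathcal A$, so that $Z=\partial D$. By the same lemma, an arbitrarily small change of $g$ at positive times makes $Y$ reach $Z$. Lemma \ref{entire} again gives (\ref{minf}).

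Suppose next that $Y_j\in U^\circ$ for all integers $j\ge a$, where $a$ is a positive integer. We remove this harmless excursion from $g_n$. By Lemma \ref{inverse} there is $v\in C_c^\infty$ with $\|g-\J v\|\le\frac12\|g\|$. Increase $a$ so that $v=0$ on $[a,\infty)$. On this half-line, $Y^n$ is also driven by $\K(g_n-\J v)$. For fixed $\ell$ and large $n$, it is calm on $[a,a+\ell]$ and $t_n>a+\ell$. By weak convergence,
\[
m(\ell)\le\lim_n\tfrac12\|g_n-\J v\|^2=m_\infty+\tfrac12\|g-\J v\|^2-\tfrac12\|g\|^2\le m_\infty-\tfrac38\|g\|^2.
\]
Since $\ell$ is arbitrary, this case cannot occur. Thus (\ref{minf}) holds.

Now fix $\ell$ with $m(\ell)\ge V_Z-\delta/4$. We claim that, for some $L$, every control with $\K g\in\mathfrak S_Z(\ell,L)$ has $\frac12\|g\|^2\ge V_Z-\delta/2$. If not, choose a counterexample $g_L$ for each $L$. Property (a) is excluded by the definition of $m(\ell)$, so (b) holds. Passing to a weak limit, we obtain $g$ with $\frac12\|g\|^2\le V_Z-\delta/2$, together with a trajectory that is calm on $[0,\ell]$, stays in $\bar D$ afterwards, and lies outside $U^\circ$ at infinitely many positive integer times. Lemma \ref{dichotomy} gives $Z=\partial D$ and $m(\ell)\le\frac12\|g\|^2$, a contradiction. The claim and the large deviation upper bound in (P3) prove the lemma. \qed

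\medskip
Given $\ell<L$, call an integer $j$ an {\it alarm} if the driver $\e B$ on $[j,j+L]$, translated to $[0,L]$, belongs to $\mathfrak S_{\partial D}(\ell,L)$. By stationarity, this has the same probability for all $j$.

\begin{lem}\label{renew}
Let $Y$ be a trajectory driven by $\e B$ that is calm on $[j_0,j_0+\ell]$. If there is no alarm in $[j_0,j_1]$, then $Y$ stays in $D$ on $[j_0+\ell,j_1]$. Moreover, for $j_0\le i\le j_1$, it lies in $U$ at some integer time in $[i,i+L]$.
\end{lem}
\para{Proof:} Suppose that $Y$ is calm on $[j,j+\ell]$ and $j$ is not an alarm. As (a) fails, $Y$ stays in $D$ on $[j+\ell,j+L]$. As (b) fails, $Y$ is calm on $[j',j'+\ell]$ for some $j<j'\le j+L-\ell$. Iterating this from $j=j_0$ gives both assertions. \qed

\medskip
The last estimate replaces the independent trials of the Markovian proof.
\begin{lem}\label{trials}
Let $\delta>0$ and $\ell\ge1$. There are an integer $T$ and $\e_0>0$ with the following property. Let $\e<\e_0$, let $n\ge1$ and $t_0\ge0$ be integers, and put $I=[t_0,t_0+nT]$. If $Y$ is driven by $\e B$ and $Y_{t_0}$ is $\F_{t_0}$-measurable, then
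\begin{equation}\label{tail}
\P(Y\text{ stays in }D\text{ on }I)\le\exp\big(-ne^{-(\bar V+\delta)/\e^2}\big)+2e^{-cn^\theta}.
\end{equation}
Moreover, the probability that $Y$ stays in $D$ on $I$ and is calm on no interval $[j,j+\ell]\subset I$ is at most
\begin{equation}\label{hang}
\exp\big(-ne^{-\delta/\e^2}\big)+2e^{-cn^\theta}.
\end{equation}
\end{lem}
\para{Proof:} For (\ref{tail}), put $A=\bar V+\delta/2$ and say that a trajectory succeeds if it leaves $\bar D$. For (\ref{hang}), put $A=\delta/2$ and say that it succeeds if it leaves $\bar D$ or lies in $U^\circ$ at $\ell+1$ consecutive integer times. In both cases success is an open condition.

We claim that for each $y\in\bar D$ there is a control $g$, vanishing at negative times, with $\K g\in C^1$ and $\frac12\|g\|^2\le A$, under which the trajectory from $y$ succeeds. By (A4), the point $\phi^0_1(y)$ lies in $\bar{\mathcal E}$ or in $\mathcal A$. In the first case we steer to a nearby point of $\mathcal E$ during $[0,1]$. In the second case $g=0$ suffices for (\ref{hang}). For (\ref{tail}), (A4) and the continuity of $V$ give $z\notin\bar D$ with $V(z)<A$. By density there is $g^*\in C_c^\infty(0,\infty)$ with $\frac12\|g^*\|^2\le A$ such that $\psi^{g^*}$ leaves $\bar D$. Since $\phi^0_j(y)\to0$, the control $g^*(\cdot-j)$ works for large $j$. This proves the claim.

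By (P1), (P2) and the compactness of $\bar D$, there are $T$, $\eta'>0$ and a Borel choice $y\mapsto g^y$ among finitely many such controls with the following property: the trajectory from $y$ driven by $\omega+\K g^y$ succeeds within $[0,T]$ whenever $\|\omega\|_{[0,T]}\le\eta'$. Put $g^y=0$ for $y\notin\bar D$. Let $t_k=t_0+kT$, let $g_k$ be the control $g^{Y_{t_k}}$ delayed by $t_k$, and set
\[
Q_k=\{\|\e B\|_{[t_k,t_{k+1}]}\le\eta'\},\qquad Q_k'=\{\|\e B-\K g_k\|_{[t_k,t_{k+1}]}\le\eta'\}.
\]
In both cases the event to be estimated is contained in $N=\bigcap_{k<n}(Q_k')^c$.

Let $\gamma_k$ be the indicator of $\{\P(Q_k|\F_{t_k})\ge\frac12\}$. The Cameron--Martin formula for $W$ on $[t_k,t_{k+1}]$ gives
\[
\P(Q_k'|\F_{t_k})\ge e^{-A/\e^2}\,\E\Big[\mathbf 1_{Q_k}\exp\Big(-\frac1\e\int_{t_k}^{t_{k+1}}g_k\cdot\d W\Big)\Big|\F_{t_k}\Big].
\]
By Chebyshev's inequality, the stochastic integral exceeds $2\sqrt{2A}$ with conditional probability at most $\frac14$. Therefore
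\[
\P(Q_k'|\F_{t_k})\ge p\gamma_k,\qquad p:=\tfrac14\exp\big(-A\e^{-2}-2\sqrt{2A}\,\e^{-1}\big).
\]
It follows that $\prod_{k<j}\mathbf 1_{(Q_k')^c}(1-p)^{-\gamma_k}$ is a supermartingale in $j$, and so
\[
\P\Big(N\cap\Big\{\sum_{k<n}\gamma_k\ge n/2\Big\}\Big)\le e^{-np/2}.
\]
If $\sum_{k<n}\gamma_k<n/2$, then $\sum_{k<n}\P(Q_k^c|\F_{t_k})>n/4$. Thus one of the sums
\[
\sum_{k<n}\mathbf 1_{Q_k^c},\qquad \sum_{k<n}\big(\P(Q_k^c|\F_{t_k})-\mathbf 1_{Q_k^c}\big)
\]
is at least $n/8$. For the first sum this has probability at most $e^{-cn^\theta}$ when $\e$ is small, by (P3) and Lemma \ref{decouple}(ii). For the second, Azuma's inequality gives the bound $e^{-n/128}$. Finally, $p/2\ge e^{-(A+\delta/2)/\e^2}$ for small $\e$. \qed

\subsection{The Proof of Theorem \ref{thm1}}
The properties of $V$ were proved in Lemma \ref{entire}. The rest of the argument has three steps.

\para{Step 1: Upper bound for the exit time.}
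Apply (\ref{tail}) with $\delta/2$ in place of $\delta$ and sum over $n$. For every $\delta>0$ we obtain
\begin{equation}\label{upper}
\P\big(\tau^\e>e^{(\bar V+\delta)/\e^2}\big)\to0,\qquad \E\big(\tau^\e-e^{(\bar V+\delta)/\e^2}\big)_+\to0.
\end{equation}

\para{Step 2: Lower bound for the exit time.}
Fix an integer $T_0$ with $\phi^0_{T_0}(x)\in U^\circ$. By (P1) and (P3), for every $\ell$ and small $\e$,
\begin{equation}\label{start}
\P\big(X^\e\text{ stays in }D\text{ on }[0,T_0+\ell]\text{ and is calm on }[T_0,T_0+\ell]\big)\ge1-e^{-c_\ell/\e^2}.
\end{equation}
Choose $\ell$ and $L$ by Lemma \ref{alarm} with $Z=\partial D$. On the event in (\ref{start}), Lemma \ref{renew} shows that an exit by time $t$ requires an alarm in $[0,t+1]$. Hence
\[
\P(\tau^\e\le t)\le e^{-c_\ell/\e^2}+(t+2)e^{-(\bar V-\delta)/\e^2}.
\]
The right side tends to zero for $t=e^{(\bar V-2\delta)/\e^2}$ and small $\delta$. Together with (\ref{upper}), this proves (i).

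\para{Step 3: The exit point.}
Let $3\delta=V_Z-\bar V>0$, and choose $\ell$ and $L$ by Lemma \ref{alarm} for $Z$. Suppose that the event in (\ref{start}) occurs and that $X^\e_{\tau^\e}\in Z$. Let $j$ be the largest integer such that $j+\ell\le\tau^\e$ and $X^\e$ is calm on $[j,j+\ell]$. The translated trajectory has property (a) if $\tau^\e\le j+L$, and property (b) otherwise. Therefore
\[
\P(X^\e_{\tau^\e}\in Z)\le e^{-c_\ell/\e^2}+\P\big(\tau^\e>e^{(\bar V+\delta)/\e^2}\big)+2e^{(\bar V+\delta)/\e^2}e^{-(V_Z-\delta)/\e^2}.
\]
All three terms tend to zero, which proves (ii). \qed

\section{The exponential law}\label{se-4}
\begin{thm}\label{thm2}
Assume {\rm(A1)--(A4)}. There are numbers $\beta_\e>0$, independent of the initial point $x$, such that
\[
\lim_{\e\to0}\P(\tau^\e>t\beta_\e)=e^{-t}\quad\text{for all }t>0,\qquad \lim_{\e\to0}\frac{\E\tau^\e}{\beta_\e}=1.
\]
In particular, $\tau^\e/\E\tau^\e$ converges in law to a standard exponential variable.
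\end{thm}

We divide time into windows of length $\Delta$ and reset the solution once in each window. The reset cannot be made at the breakpoint itself, since Remark \ref{naive} shows that this may create exits at a higher exponential rate. We therefore wait for a long quiet stretch. Put
\[
\Delta=\lfloor e^{\bar V/(2\e^2)}\rfloor,\qquad u=\lceil\e^{-3}\rceil.
\]
For $k\ge0$, let $R_k$ be the smallest time $r\in\{k\Delta,k\Delta+u,k\Delta+2u,\dots\}$ such that $r+u+1\le(k+1)\Delta$ and $[r,r+u]$ is quiet for $\e B$. Put $R_k=\infty$ if there is none. Then $S_k=R_k+u$ is a stopping time. Define the auxiliary processes and their exit events by
\begin{align*}
\hat X^k_t&=\phi_{R_k,t}(0,\e B),\qquad t\ge R_k,\\
E_k&=\{S_k<\infty,\ \hat X^k_t\notin D\text{ for some }t\in[S_k,(k+1)\Delta]\},
\end{align*}
and set $\hat X^{-1}=X^\e$. The event $E_k$ depends only on the increments of $B$ in $[k\Delta,(k+1)\Delta]$. Its probability $q=q_\e$ depends neither on $k$ nor on $x$.

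\subsection{Comparison with the Auxiliary Processes}
\begin{lem}\label{compare}
There is $c_1>0$ such that, for small $\e$ and all integers $1\le n\le e^{3\bar V/(4\e^2)}$,
\[
\big|\P(\tau^\e>n\Delta)-\P(E_0^c\cap\dots\cap E_{n-1}^c)\big|\le e^{-c_1/\e^2}.
\]
\end{lem}
\para{Proof:} Put $\delta=\bar V/20$ and $\Theta=\lceil e^{\delta/\e^2}\rceil$. Choose $\ell$ and $L$ by Lemma \ref{alarm} with $Z=\partial D$. By (P3), there is a constant $M$ with $\P(\|\e B\|_{[0,\ell+1]}>M)\le e^{-3\bar V/\e^2}$ for small $\e$. We take $\e$ so small that $u/2\ge L+T_0+\ell$ and $2\Theta\le\Delta$.

\para{Step 1: Localization.}
Let $G$ be the event on which the following five properties hold.
\begin{enumerate}
\item[(G1)] $X^\e$ stays in $D$ on $[0,T_0]$, $X^\e_{T_0}\in U$, and $R_0=0$.
\item[(G2)] There is no alarm in $[k\Delta-\Theta,k\Delta+\Theta]$ for $0\le k<n$.
\item[(G3)] $S_k+1\le k\Delta+\Theta$ for $0\le k<n$.
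\item[(G4)] For $1\le k<n$ with $S_{k-1}\le k\Delta-\Theta$, within $[k\Delta-\Theta,k\Delta]$ the process $\hat X^{k-1}$ either leaves $D$ or is calm on some interval of length $\ell$.
\item[(G5)] $\|\e B\|_{[j,j+\ell+1]}\le M$ for all integers $0\le j<n\Delta$.
\end{enumerate}
By (P3), a given interval of length $u$ fails to be quiet with probability at most $Cue^{-c/\e^2}$. With (\ref{start}), this shows that (G1) fails with probability at most $e^{-c/\e^2}$. By Lemma \ref{alarm}, (G2) fails with probability at most
\[
n(2\Theta+1)e^{-(\bar V-\delta)/\e^2}\le Ce^{-3\bar V/(20\e^2)}.
\]
Lemma \ref{decouple}(i), applied to $\lfloor(\Theta-1)/u\rfloor$ windows of length $u$, bounds the probability that (G3) fails by $n\exp(-e^{c/\e^2})$. The same bound holds for (G4), by (\ref{hang}) with $\delta/2$ in place of $\delta$, $t_0=k\Delta-\Theta$ and $\lfloor\Theta/T\rfloor$ trials. Here we use that $\hat X^{k-1}_{t_0}$ is $\F_{t_0}$-measurable on the event $\{S_{k-1}\le t_0\}\in\F_{t_0}$. Finally, (G5) fails with probability at most $n\Delta e^{-3\bar V/\e^2}\le e^{-\bar V/\e^2}$. Thus $\P(G^c)\le e^{-c/\e^2}$.

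\para{Step 2: Realizing the resets by a shift of the noise.}
For $0\le k<n$ we define a process $v^k$. Suppose that $S_k<\infty$, that $\hat X^{k-1}$ is defined, and that the points $y=\hat X^{k-1}_{S_k-\ell}$ and $y'=\hat X^k_{S_k-\ell}$ satisfy
\begin{equation}\label{close}
|y-y'|\le2\rho e^{-\kappa u/2}.
\end{equation}
Then let $v^k$ be given by Lemma \ref{steer} with $s=S_k-\ell$, $r=S_k$ and $\omega=\e B$. In all other cases put $v^k=0$. The process $v^k$ is adapted, because it vanishes before $S_k$ and the points $y,y'$ are known at that time. By Lemma \ref{inverse},
\[
g=\e^{-1}\sum_{k<n}\J v^k
\]
is a progressively measurable control that vanishes at negative times. Under (G5), Lemma \ref{steer} gives
\[
\|g\|\le Cn\e^{-1}e^{-\kappa u/2}\le e^{-\bar V/\e^2}
\]
for small $\e$, since $u\ge\e^{-3}$. Let $\tilde X$ be the trajectory from $x$ driven by $\e(B+\K g)$, and let $\tilde\tau$ be its exit time from $D$. By (P2), $\tilde\tau$ is the same function of $B+\K g$ as $\tau^\e$ is of $B$. Lemma \ref{girsanov} yields
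\begin{equation}\label{tv}
|\P(\tilde\tau>n\Delta)-\P(\tau^\e>n\Delta)|\le2e^{-\bar V/\e^2}.
\end{equation}

\para{Step 3: Identification of the exit.}
We show that, on $G$,
\begin{equation}\label{ident}
\{\tilde\tau>n\Delta\}=E_0^c\cap\dots\cap E_{n-1}^c.
\end{equation}
Fix $k<n$. Suppose that none of $E_0,\dots,E_{k-1}$ occurs, that $\tilde\tau>k\Delta$, and that $\tilde X_{k\Delta}=\hat X^{k-1}_{k\Delta}$. This holds for $k=0$.

We claim that $\hat X^{k-1}$ stays in $D$ on $[k\Delta,S_k]$ and lies in $U$ at some integer time in $[R_k,R_k+L+T_0]$. For $k=0$, this follows from (G1) and (\ref{quiet}). Let $k\ge1$. Since $E_{k-1}$ does not occur, (G3) and (G4) show that $\hat X^{k-1}$ is calm on an interval of length $\ell$ in $[k\Delta-\Theta,k\Delta]$. The claim then follows from (G2), (G3) and Lemma \ref{renew}.

The interval $[R_k,S_k]$ is quiet. By (\ref{quiet}), both $\hat X^{k-1}$ and $\hat X^k$ are calm on $[R_k+L+T_0,S_k]$, and their distance shrinks there by a factor $e^{-\kappa}$ per unit of time. Hence (\ref{close}) holds. By Lemma \ref{steer},
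\[
\tilde X_t=\begin{cases}
\hat X^{k-1}_t,& k\Delta\le t\le S_k,\\
\phi_{S_k-\ell,t}(y_t,\e B),& S_k\le t\le S_k+1,\\
\hat X^k_t,& S_k+1\le t\le(k+1)\Delta,
\end{cases}
\]
where $y_t$ lies on the segment $[y,y']\subset U$. Every trajectory driven by $\e B$ that starts in $U$ at time $S_k-\ell$ is calm on $[S_k-\ell,S_k]$. By (G2), (G3) and Lemma \ref{renew}, it stays in $D$ on $[S_k,S_k+1]$. So neither $\tilde X$ nor $\hat X^k$ leaves $D$ during this interval.

Consequently $\tilde\tau\le(k+1)\Delta$ if and only if $E_k$ occurs. If $E_k$ does not occur, the induction hypothesis holds for $k+1$. This proves (\ref{ident}), and the lemma follows from (\ref{tv}) and Step 1. \qed

\subsection{The Proof of Theorem \ref{thm2}}
We take $\beta_\e=\Delta/q$ and proceed in three steps.

\para{Step 1: The size of $q$.}
Let $0<\delta<\bar V/4$, and choose $\ell$ and $L$ by Lemma \ref{alarm}. For small $\e$, the process $\hat X^0$ is calm on $[S_0-\ell,S_0]$ whenever $S_0<\infty$. By Lemma \ref{renew}, the event $E_0$ requires an alarm in $[0,\Delta]$. Thus $q\le(\Delta+1)e^{-(\bar V-\delta)/\e^2}$.

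Next take $n=\lceil e^{(\bar V/2+\delta)/\e^2}\rceil$. By (\ref{upper}), $\P(\tau^\e>n\Delta)\to0$. Lemma \ref{compare} then gives $\P(\bigcup_{k<n}E_k)\to1$, so that $nq\ge\frac12$ for small $\e$. Since $\delta$ is arbitrary,
\begin{equation}\label{qsize}
\e^2\log q\to-\bar V/2,\qquad \e^2\log\beta_\e\to\bar V.
\end{equation}

\para{Step 2: Convergence in law.}
Let $t>0$, and let $n$ be $\lfloor t/q\rfloor$ or $\lceil t/q\rceil$. By (\ref{qsize}), Lemma \ref{compare} applies for small $\e$. Together with Lemma \ref{decouple}(iii), it gives $\P(\tau^\e>n\Delta)\to e^{-t}$. Hence $\P(\tau^\e>t\beta_\e)\to e^{-t}$.

\para{Step 3: Convergence of the mean.}
Put $N=\lceil1/q\rceil$, so that $N\Delta/\beta_\e\to1$, and let
\[
F_j=\bigcap_{jN\le k<(j+1)N}E_k^c.
\]
These events belong to consecutive windows of length $N\Delta$. By Lemma \ref{decouple}(iii), their common probability tends to $e^{-1}<\frac12$. Lemmas \ref{decouple}(i) and \ref{compare} give
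\[
\P(\tau^\e>jN\Delta)\le e^{-cj^\theta}+e^{-c_1/\e^2}\qquad\text{if }N\le jN\le e^{3\bar V/(4\e^2)}.
\]
Fix $0<\delta<\frac12\min(c_1,\bar V/4)$ and put $T_\e=e^{(\bar V+\delta)/\e^2}$. For small $\e$, the last bound applies to all $1\le j\le T_\e/(N\Delta)$. By (\ref{qsize}), there are at most $e^{2\delta/\e^2}$ such $j$. For every integer $K\ge1$ we obtain
\[
\E\Big(\frac{\tau^\e}{N\Delta}-K\Big)_+\le\sum_{j\ge K}e^{-cj^\theta}+e^{(2\delta-c_1)/\e^2}+\frac{\E(\tau^\e-T_\e)_+}{N\Delta}.
\]
The last two terms tend to zero as $\e\to0$, by the choice of $\delta$ and by (\ref{upper}). The first tends to zero as $K\to\infty$. Combined with Step 2, this shows that $\E\tau^\e/\beta_\e\to1$. \qed

\appendix
\section{}
This appendix proves Lemma \ref{decouple}. We use the following result of Chen, Dafnis and Paouris \cite[Theorem 1]{CDP}. Let $(\Xi_1,\dots,\Xi_r)$ be a centered Gaussian vector with finite-dimensional blocks and covariance matrix $\Sigma=(\Sigma_{jl})$. Let $p_j>0$ and $P=\mathrm{diag}(p_1\Sigma_{11},\dots,p_r\Sigma_{rr})$. If $\Sigma\le P$, then all nonnegative measurable functions $f_j$ satisfy
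\[
\E\prod_jf_j(\Xi_j)\le\prod_j\big(\E f_j(\Xi_j)^{p_j}\big)^{1/p_j}.
\]
If $\Sigma\ge P$, the reverse inequality holds.

Let $\varrho_k$ be the supremum of the correlations between a linear combination of increments of $B$ in $[0,1]$ and one in $[k,k+1]$. The components are independent, so $\varrho_k$ is the largest of the corresponding numbers for the single components. By self-similarity and stationarity, the same numbers describe windows of any length. Related estimates appear in Norros and Saksman \cite{NS}. We include a proof of the two that we need.

\begin{lem}\label{corr}
We have $\varrho_*:=\sup_{k\ge1}\varrho_k<1$ and $\varrho_k\le Ck^{-\theta}$.
\end{lem}
\para{Proof:} Consider one component, with Hurst parameter $H$. For a compactly supported step function $f$,
\[
\mathcal N(f)^2:=\E\Big(\int f\,\d B\Big)^2=c_H\int_\R|\hat f(\xi)|^2|\xi|^{1-2H}\,\d\xi.
\]
Since $|1-2H|<1$, the weight belongs to the Muckenhoupt class $A_2$, and the Hilbert transform is bounded on this weighted $L^2$ space \cite{HMW}. So multiplication by $\mathbf 1_{[0,\infty)}$ is bounded for $\mathcal N$. Thus there is $M\ge1$ such that $\mathcal N(f_+)\le M\mathcal N(f_++\lambda f_-)$ for all real $\lambda$, whenever $f_+$ and $f_-$ are supported in the positive and the negative half-line. Minimizing over $\lambda$ shows that their correlation is at most $\sqrt{1-M^{-2}}$. This proves the first assertion.

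Let $k\ge2$, let $f_1,f_2$ be supported in $[0,1]$, and let $\zeta\in C_c^\infty(-\frac14,\frac54)$ equal $1$ on $[0,1]$. The covariance of $\int f_1\,\d B$ and $\int f_2(\cdot-k)\,\d B$ is
\[
H(2H-1)\iint f_1(s)f_2(t)\,\zeta(s)\zeta(t)(k+t-s)^{2H-2}\,\d s\,\d t.
\]
The kernel is compactly supported, and its derivatives up to order four are $O(k^{2H-2})$. Hence its Fourier transform is bounded by $Ck^{2H-2}(1+\xi_1^2)^{-1}(1+\xi_2^2)^{-1}$. Moreover
\[
\int\frac{|\hat f(\xi)|}{1+\xi^2}\,\d\xi\le C\mathcal N(f)\Big(\int\frac{|\xi|^{2H-1}}{(1+\xi^2)^2}\,\d\xi\Big)^{1/2}\le C\mathcal N(f).
\]
The correlation is therefore at most $Ck^{2H-2}\le Ck^{-\theta}$. \qed

\para{The Proof of Lemma \ref{decouple}:}
Let $k_1,\dots,k_r$ be distinct integers and put $s_j=\sum_{l\ne j}\varrho_{|k_j-k_l|}$. If $\xi_j$ is a linear combination of increments in the window $k_j$, then
\[
\sum_j(1-s_j)\E\xi_j^2\le\E\Big(\sum_j\xi_j\Big)^2\le\sum_j(1+s_j)\E\xi_j^2.
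\]
Let $f_j$ be bounded, nonnegative and $\mathscr G_{k_j}$-measurable. Apply the result of \cite{CDP} to the conditional expectation of $f_j$ given finitely many increments in its window, and pass to the limit by martingale convergence. We obtain
\begin{equation}\label{hyper}
\prod_j\|f_j\|_{L^{1-s_j}}\le\E\prod_jf_j\le\prod_j\|f_j\|_{L^{1+s_j}},
\end{equation}
where the lower bound requires all $s_j<1$.

For $n$ consecutive windows, Lemma \ref{corr} gives $1+s_j\le p:=Cn^{1-\theta}$. Taking $f_k=\mathbf 1_{F_k}$ yields the bound $2^{-n/p}$, which proves (i). For (ii), take $f_k=\exp(16\cdot\mathbf 1_{F_k}/p)$, so that $\E f_k^p\le2$. Markov's inequality gives the bound $e^{-2n/p}2^{n/p}\le e^{-n/p}$.

For (iii), it suffices to prove that the $r$-th factorial moment converges to $t^r$ for each $r\ge1$. This moment is the sum of $\P(F_{k_1}\cap\dots\cap F_{k_r})$ over ordered tuples of distinct indices below $n$. Put $\Lambda=\log(1/q)$ and $M=\lceil\Lambda^{2/\theta}\rceil$.

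If all mutual distances in a tuple exceed $M$, then $s_j=O(\Lambda^{-2})$. By (\ref{hyper}), its probability is $q^r(1+o(1))$, uniformly over such tuples. There are $n^r(1+o(1))$ of them, so their contribution tends to $t^r$.

Split any other tuple into maximal clusters in which consecutive indices are at distance at most $M$. Suppose that there are $a$ singletons and $a'\ge1$ larger clusters. The number of such tuples is at most $C_rn^{a+a'}M^r$. Keep the singletons and two indices from each larger cluster. For this smaller family, $s_j=O(\Lambda^{-2})$ for the singletons, and $s_j\le\varrho_*+O(\Lambda^{-2})$ for the other indices. Fix $\varrho'\in(\varrho_*,1)$. By (\ref{hyper}), the probability is at most $Cq^{a+2a'/(1+\varrho')}$ for small $q$. These tuples therefore contribute at most
\[
C_{r,t}M^rq^{(1-\varrho')/(1+\varrho')},
\]
which tends to zero. \qed

\section{}
Here we prove Lemmas \ref{inverse}, \ref{girsanov} and \ref{steer}.

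\para{The Proof of Lemma \ref{inverse}:}
We work with one component and put $\nu=H-\frac12\in(-\frac12,\alpha)$. Let $\mathcal D^0v=v$ and
\[
\mathcal D^\nu v(t)=\begin{cases}
\dfrac{\nu}{\Gamma(1-\nu)}\displaystyle\int_0^\infty\frac{v(t)-v(t-r)}{r^{1+\nu}}\,\d r,&\nu>0,\\[3mm]
\dfrac1{\Gamma(-\nu)}\displaystyle\int_0^\infty\frac{v(t-r)}{r^{1+\nu}}\,\d r,&\nu<0.
\end{cases}
\]
Define $\J v=(a\Gamma(1+\nu))^{-1}\mathcal D^\nu v$, where $a$ is the constant in the kernel of this component. The operator $\J$ is causal. If $v$ is supported in $[s,s+1]$, then $\J v$ is continuous, vanishes before $s$, and satisfies
\[
|\J v(t)|\le C\|v\|_{C^\alpha}(1+t-s)^{-1-\nu},\qquad t\ge s.
\]
The right side is square integrable. On controls supported in a half-line $[s,\infty)$, $\K$ is $a\Gamma(1+\nu)$ times the fractional integral of order $1+\nu$, up to an additive constant. The composition rules of fractional calculus \cite{SKM} give $(\K\J v)'=v$.

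Finally, $\J$ is a Fourier multiplier whose symbol $\mu$ has modulus $c|\xi|^\nu$. If $g$ is orthogonal to $\J(C_c^\infty)$, then the locally integrable tempered function $\bar\mu\hat g$ vanishes as a distribution. Hence $g=0$. \qed

\para{The Proof of Lemma \ref{girsanov}:}
Let $g'$ be $g$ switched off at the first time $t$ with $\int_0^t|g_s|^2\,\d s=a^2$. Then $\|g'\|\le a$, and $g'=g$ in $L^2$ on $\{\|g\|\le a\}$. Define
\[
\d\mathbb Q=\exp\Big(-\int_0^\infty g'\cdot\d W-\frac12\|g'\|^2\Big)\d\P.
\]
By Girsanov's theorem, $W+\int_0^\cdot g'_s\,\d s$ is a two-sided Bm under $\mathbb Q$. So the law of $B+\K g'$ under $\mathbb Q$ is the law of $B$ under $\P$. The relative entropy of $\P$ with respect to $\mathbb Q$ equals $\frac12\E\|g'\|^2\le a^2/2$. By Pinsker's inequality, their total variation distance is at most $a/2$. Replacing $g'$ by $g$ adds at most $\P(\|g\|>a)$. \qed

\para{The Proof of Lemma \ref{steer}:}
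Put $Y_t=\phi_{s,t}(y_t,\omega)$. For smooth $\omega$, the chain rule and the identity $\sigma\sigma^+=\mathrm{Id}$ give
\[
\dot Y_t=b(Y_t)+\sigma(Y_t)\dot\omega_t+\nabla\phi_{s,t}(y_t,\omega)\dot y_t=b(Y_t)+\sigma(Y_t)(\dot\omega_t+v_t).
\]
A general driver is a limit of smooth ones. By (P1), the corresponding functions $Y$ and $v$ converge uniformly, and (P2) gives the first assertion.

The derivatives $\dot y_t$ and $\ddot y_t$ are supported in $[r,r+1]$ and bounded by $C|y-y'|$. By (A1) and (P1), the matrix $\sigma^+(\phi_{s,t}(y_t))\nabla\phi_{s,t}(y_t)$ has $C^\alpha$ norm at most $C_R$ on this interval. Hence $\|v\|_{C^\alpha}\le C_R|y-y'|$, and Lemma \ref{inverse} gives the bound on $\|\J v\|$. \qed

\end{document}
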